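\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wsto}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dive}{div}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

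\title[Frame-indifferent structured deformations]{Explicit energies for frame-indifferent structured deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The least energy of the structured deformations compatible with a given macroscopic deformation is computed in closed form, in every dimension, for stiff bodies whose natural states are the rotations.
In the plane the whole Choksi--Fonseca density is found.
For the squared distance to the rotations, the exact yield point under hydrostatic compression is determined, and so is the quasiconvex envelope on an explicit ball.
The lower bounds follow from a new truncation theorem for Jacobians, which shows that the determinant extends from the unit ball to a quasiconvex function with the same Lipschitz constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

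A solid can accommodate a prescribed change of shape by straining, or by breaking into small pieces that slip, separate, and rotate.
A theory that allows for both responses should tell which one occurs, and at what cost.
The \emph{structured deformations} of Del Piero and Owen \cite{DPO} supply the kinematics for this question.
The macroscopic deformation $g$ of a body $\Omega\subset\R^N$ is paired with a field $G$ that records the smooth part of the deformation at small scales, so that $\nabla g-G$ measures the disarrangements.
Choksi and Fonseca \cite{CF} supplied the energetics, by relaxing
\begin{equation}\label{E-general}
\int_\Omega W(\nabla u)\,\de x+\int_{\Omega\cap S_u}\psi([u],\nu_u)\,\de\cH^{N-1}
\end{equation}
along sequences in $SBV$ for which $u_n$ tends to $g$ and $\nabla u_n$ tends weakly to $G$.
Kr\"omer, Kru\v{z}\'ik, Morandotti, and Zappale \cite{KKMZ} extended the relaxed energy $I(g,G;\Omega)$ to $g\in BV$ and measure-valued $G$.
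They showed that it is entirely determined by one function, the bulk density $H(A,B)$.
Representation theorems are now available for linearized elasticity \cite{FMZ}, general surface terms \cite{DF}, and general differential operators \cite{DZ}.

In all these results the density is the value of a cell problem, and to draw mechanical conclusions one has to solve that problem.
This has been done in one dimension \cite{CDFO} and for purely interfacial energies \cite{OP,BMMO,Sil}.
A convex $W$ can be added to the latter without difficulty, but without convexity the bulk and surface terms interact \cite{Lar}.
The basic case of finite elasticity, in which $W$ vanishes precisely on $SO(N)$, is not convex.
To our knowledge no formula was known for it in any dimension $N\geq2$.
The difficulty lies in the lower bound.
When $\psi$ is one-homogeneous the relaxed energy grows linearly in $\nabla g$, and a polyconvex function of linear growth is convex.
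The usual tool for detecting the orientation of the small pieces is therefore unavailable.

In this paper we overcome this difficulty for $\psi(\lambda,\nu)=\kappa|\lambda|$, which is the only one-homogeneous surface density that is frame-indifferent and isotropic.
Our main result, Theorem~\ref{thm:main}, concerns the macroscopic energy $h(A)=\inf_BH(A,B)$.
If $W$ vanishes on $SO(N)$ and grows steeply enough away from it, then in every dimension
\begin{equation}\label{intro-K}
h(A)=\kappa\Big(\sum_{i=1}^N(\lambda_i(A)-1)^++1-\det\Pi(A)\Big).
\end{equation}
Here $\lambda_i(A)$ are the singular values of $A$, and $\Pi(A)$ is obtained from $A$ by truncating them at~$1$.
The same formula holds, up to an explicit error, for any sufficiently stiff material.
In the plane we go further and compute $H(A,B)$ for all $A$ and $B$ for a model energy, and hence the energy of every measure structured deformation (Theorem~\ref{thm:plane}).
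In Theorem~\ref{thm:elastic} we treat $W=\dist^2(\cdot,SO(N))$ and find the exact range of dilations and compressions for which the body stays elastic.
It turns out to yield earlier in compression than in tension.
The same theorem gives the quasiconvex envelope of $\dist^2(\cdot,SO(N))$ on an explicit ball.
This envelope is classical for $N=2$, and is listed as unknown for $N=3$ in \cite[Appendix~A.2.3]{MGN}.

All lower bounds come from one analytic fact, Theorem~\ref{thm:qc}.
The determinant, restricted to the contractions, has an explicit quasiconvex extension that is $1$-Lipschitz for the nuclear norm.
Extensions of linear growth with unspecified constants follow from the truncation theorems of Zhang \cite{Zha} and M\"uller \cite{Mul}; see \cite{CKK}.
Formula \eqref{intro-K}, however, needs the sharp constant.
For $N=2$ our extension is the function of Burkholder and \v{S}ver\'ak \cite{Sve}.
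Its quasiconvexity, which implies Iwaniec's conjecture on the Beurling--Ahlfors transform, was proved very recently in \cite{A+}, after the case of symmetric matrices \cite{Gue}.
Higher-dimensional developments concern differential forms and mappings of bounded distortion \cite{A+,SHI}.
For $N\geq3$, writing the Jacobian as a product of two closed forms involves minors of order at least two, and our energies do not control them.

We use a different argument, based on a truncation theorem for Jacobians (Theorem~\ref{thm:trunc}).
We first spread the excess stretch of a map by a \emph{scalar} obstacle problem.
This is the decomposition that Ouyang, Spector, and Stockdale \cite{OSS} used, with the fractional Laplacian, for Riesz transforms.
The resulting potential then serves as the weight in a total variation problem of Rudin--Osher--Fatemi type \cite{ROF} for the nuclear norm.
A pointwise inequality for rotation fields shows that the solution has Jacobian at most one.

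\section{Setting and the explicit form of the energy}\label{sec:setting}

We refer to \cite{AFP} for functions of bounded variation and to \cite{Dac} for quasiconvexity and signed singular values.
Let $N\geq2$, $\M\coloneqq\R^{N\times N}$, and $J\coloneqq\diag(-1,1,\dots,1)$.
Every $F\in\M$ can be written as
\[
F=R_1\diag(s_1,\dots,s_N)R_2,\qquad R_1,R_2\in SO(N),\qquad |s_1|\leq s_2\leq\dots\leq s_N .
\]
Besides the Euclidean norm $|F|$ we use the nuclear norm $|F|_1\coloneqq\sum_i|s_i|$ and its dual, the operator norm $|F|_\infty\coloneqq s_N$.
\emph{Lipschitz constants of functions on $\M$ always refer to $|\cdot|_1$.}
The function
\[
\ell(F)\coloneqq\sum_{i=1}^Ns_i=\max_{R\in SO(N)}R:F
\]
is nonnegative, convex, and $1$-Lipschitz.
We let $\cB\coloneqq\{|F|_\infty\leq1\}$ and denote by $\Pi$ the Euclidean projection onto $\cB$.
It replaces each $s_i$ by the nearest point of $[-1,1]$.
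Finally, we set
\[
D(F)\coloneqq\min_{R\in SO(N)}|F-R|_1,\qquad K(F)\coloneqq|F-\Pi(F)|_1+1-\det\Pi(F).
\]

Let $\Omega\subset\R^N$ be a bounded Lipschitz domain, $Q$ the unit cube centered at the origin, $W\colon\M\to[0,+\infty)$ a continuous function, and $\kappa>0$.
For $u\in SBV(\Omega;\R^N)$ our initial energy is
\[
E(u;\Omega)\coloneqq\int_\Omega W(\nabla u)\,\de x+\kappa\int_{\Omega\cap S_u}|[u]|\,\de\cH^{N-1}.
\]
The Choksi--Fonseca density and the macroscopic density are
\begin{align*}
H(A,B)&\coloneqq\inf\Big\{E(u;Q):u\in SBV(Q;\R^N),\ u=Ax\text{ on }\partial Q,\ \int_Q\nabla u\,\de x=B\Big\},\\
h(A)&\coloneqq\inf_{B\in\M}H(A,B).
\end{align*}
For a measure structured deformation $(g,G)\in BV(\Omega;\R^N)\times\cM(\Omega;\M)$, let $I(g,G;\Omega)$ be the infimum of $\liminf_nE(u_n;\Omega)$ over all sequences in $SBV$ with $u_n\wsto g$ in $BV$ and $\nabla u_n\wsto G$ in $\cM$.
Suppose that
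\begin{equation}\label{lin}
W\text{ is Lipschitz and differs from a norm by a bounded function.}
\end{equation}
Then, up to an additive constant, $W$ satisfies the hypotheses of \cite{KKMZ}.
By \cite[Theorem~2.4, Remark~2.6, and Proposition~4.2]{KKMZ}, $H$ is Lipschitz and
\begin{equation}\label{rep}
I(g,G;\Omega)=\int_\Omega H(\nabla g,G^a)\,\de x+\int_\Omega H^\infty\Big(\frac{\de(D^sg,G^s)}{\de|(D^sg,G^s)|}\Big)\,\de|(D^sg,G^s)|.
\end{equation}
Here $G^a$ is the Lebesgue density of $G$, $G^s$ is its singular part, and $H^\infty$ is the recession function of $H$.
We use \eqref{rep} only to pass from densities to functionals.

\begin{theorem}[macroscopic energy]\label{thm:main}
Assume that $W=0$ on $SO(N)$ and that $W\geq\kappa D-\eta$ for some $\eta\geq0$. Then
\[
\kappa K(A)-\eta\leq h(A)\leq\kappa K(A)\qquad\text{for all }A\in\M.
\]
In particular, $h=\kappa K$ if $\eta=0$, and $K$ is the quasiconvex envelope of $D$.
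If $\eta=0$ and \eqref{lin} holds, then for every $g\in BV(\Omega;\R^N)$
\begin{equation}\label{minG}
\min_{G\in\cM(\Omega;\M)}I(g,G;\Omega)=\kappa\int_\Omega K(\nabla g)\,\de x+\kappa|D^sg|(\Omega).
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sec:proof}.
The lower bound relies on the function
\begin{equation}\label{Lambda}
\Lambda(F)=\Lambda_N(F)\coloneqq
\begin{cases}
\max\{\det F,\ \ell(F)-N+1\}&\text{if }\ell(F)\leq N,\\
\ell(F)-N+1&\text{if }\ell(F)>N.
\end{cases}
\end{equation}
It is obtained by the gluing procedure with which \v{S}ver\'ak \cite{Sve} constructed rank-one convex functions.

\begin{theorem}[extension of the determinant]\label{thm:qc}
For every $N\geq2$, the function $\Lambda$ is quasiconvex, $1$-Lipschitz, and equal to $\det$ on $\cB$.
\end{theorem}

This is proved in Section~\ref{sec:aux}.
The case $N=2$ is due to \cite{A+}; our proof does not use it.

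\begin{remark}
One can take $\eta=0$ for $W=\gamma D$ with $\gamma\geq\kappa$, and for $W=\gamma\dist(\cdot,SO(N))$ with $\gamma\geq\kappa\sqrt N$.
Both satisfy \eqref{lin}.
For $W=\gamma\dist^2(\cdot,SO(N))$ one can take $\eta=N\kappa^2/(4\gamma)$.
\end{remark}

\begin{remark}
On $\cB$ we have $K=1-\det$.
Thus, under compression in all directions, the relaxed body behaves like a fluid at constant pressure $\kappa$.
Convex lower bounds do not see this: the convex envelope of $D$ vanishes at the origin, whereas $K(0)=1$.
As in \cite{CF,KKMZ}, the competitors $u$ are not required to be injective.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

We first rewrite the cell problems and establish the algebraic properties of $\Lambda$.
We then prove a pointwise inequality (Lemma~\ref{lem:pointwise}) and the truncation theorem, from which Theorem~\ref{thm:qc} follows.

\subsection{Equivalent descriptions of the cell problems}

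The following lemma is standard in substance; compare \cite{BBBF,CF,Sil}.
We put
\[
\hat H(A,B)\coloneqq\inf\int_Q\big(W(G)+\kappa|\nabla v-G|_1\big)\,\de x,
\]
where $v\in Ax+W^{1,\infty}_0(Q;\R^N)$ and $G\in L^\infty(Q;\M)$ has mean $B$.

\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item[(i)] $H\leq\hat H$, and $\hat H$ is convex along every line whose direction $(A',B')$ satisfies $\operatorname{rank}A'\leq1$.
\item[(ii)] If $V$ is quasiconvex and $\kappa$-Lipschitz, and $u\in SBV(Q;\R^N)$ has trace $Ax$, then
\[
V(A)\leq\int_QV(\nabla u)\,\de x+\kappa\int_{S_u}|[u]|\,\de\cH^{N-1}.
\]
\item[(iii)] $h$ is the largest quasiconvex $\kappa$-Lipschitz function below $W$.
It is the quasiconvex envelope of $F\mapsto\inf_G(W(G)+\kappa|F-G|_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By density, we may take $v$ affine and $G$ constant on each simplex of a finite triangulation.
On a simplex write $\nabla v-G=\sum_ja_j\otimes\nu_j$, with $|\nu_j|=1$ and $\sum_j|a_j|=|\nabla v-G|_1$.
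Set $u_n\coloneqq v-\frac1n\sum_ja_j\{n\,\nu_j\cdot x\}$ there, where the braces denote the fractional part.
Then $\nabla u_n=G$ and $u_n\to v$ uniformly, so the total jump of $u_n$ tends to $\int_Q|\nabla v-G|_1\,\de x$.
To keep the boundary values, do this only in $(1-\eps)Q$ and leave $v$ unchanged outside.
The mean $B$ is restored by first adding a constant of order $\eps$ to $G$.
This gives $H\leq\hat H$.
The convexity follows by filling the layers of a fine simple laminate with rescaled, almost optimal pairs $(v,G)$.

(ii) Extend $u$ by $Ax$ and let $u_\eps$ be its mollification. Then
\[
V(\nabla u_\eps)\leq V((\nabla u)_\eps)+\kappa|(D^su)_\eps|_1 .
\]
Integrate over a larger cube, use quasiconvexity, and let $\eps\to0$, recalling that $|[u]\otimes\nu_u|_1=|[u]|$.

(iii) By Dacorogna's formula, $\inf_B\hat H(\cdot,B)$ is the stated envelope.
So it is quasiconvex, $\kappa$-Lipschitz, and below $W$.
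It is at least $h$ by (i), and every function with these three properties is at most $h$ by (ii).
\end{proof}

\subsection{A Lipschitz extension of the determinant}

By the inequality between the arithmetic and geometric means,
\begin{equation}\label{amgm}
\ell(F)\leq N\quad\Longrightarrow\quad\det F\leq1 .
\end{equation}
In particular, $\Lambda$ is continuous.

\begin{lemma}\label{lem:Lambda}
\begin{enumerate}
\item[(i)] If $F\in\cB$, then $\tr F\leq\ell(F)\leq N-1+\det F$ and $\Lambda(F)=\det F$.
\item[(ii)] If $s_2\cdots s_N>1$, then $\Lambda(F)=\ell(F)-N+1$.
\item[(iii)] $\Lambda$ is $1$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The inequality $\sum s_i-N+1\leq\prod s_i$ is affine in each variable.
At a vertex of $[-1,1]^N$ with $j$ negative entries it reads $1-2j\leq(-1)^j$, which is true.

(ii) We may assume $\ell(F)\leq N$.
Put $\pi\coloneqq s_2\cdots s_N>1$ and $y\coloneqq\sum_{i\geq2}(s_i-1)$.
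Then $\pi\leq\exp y$, so $y>0$.
We have to show that $s_1(\pi-1)\leq y$.
This is clear if $s_1\leq0$.
Otherwise $0<s_1\leq1-y$, and it follows from $\pi\leq\exp y\leq1/(1-y)$.

(iii) Outside the open set $\{\Lambda>\ell-N+1\}$, the function $\Lambda$ agrees with a $1$-Lipschitz function.
Inside, it equals $\det$, whose gradient satisfies $|\cof F|_\infty=s_2\cdots s_N\leq1$ by (ii).
The claim follows by restricting the continuous function $\Lambda$ to segments.
\end{proof}

\subsection{A pointwise inequality}

A function $f$ is \emph{$L^p$-differentiable} at $x_0$ if, for some linear map $L$, the $L^p$ mean of $f(x)-f(x_0)-L(x-x_0)$ over $B_r(x_0)$ is $o(r)$.
Functions in $W^{1,p}_{\rm loc}$ have this property almost everywhere.
We also need the following result of Alberti, Bianchini, and Crippa \cite{ABC}: \emph{if $\Delta\rho$ is a Radon measure, then $\nabla\rho$ is $L^1$-differentiable almost everywhere.}
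Testing with rescaled bump functions shows that the trace of this differential is, almost everywhere, the Lebesgue density $\Delta^a\rho$ of $\Delta\rho$.
The divergence of a matrix field is taken row by row.

\begin{lemma}\label{lem:pointwise}
Let $U\subset\R^N$ be open and $0<\delta\leq1$.
Let $u\in C^1(U;\R^N)$, let $v\colon U\to\R^N$ be Lipschitz, and let $\rho\in W^{1,1}_{\rm loc}(U)$ be nonnegative, with $\Delta\rho$ a Radon measure.
Put $\Xi\coloneqq\Pi(\nabla v/\delta)$.
Assume that $\Xi\in W^{1,2}_{\rm loc}$, $\rho\,\Xi\in W^{1,1}_{\rm loc}$, and
\[
v=u+\dive(\rho\,\Xi)\quad\text{in }U.
\]
Then
\[
\ell(\nabla v)\leq\ell(\nabla u)+\Delta^a\rho\qquad\text{a.e.\ in }\{s_1(\nabla v)>\delta\}.
\]
\end{lemma}

\begin{proof}
{\bf Step 1: Choice of the point.}
The matrix $\Xi^\top\nabla v$ is symmetric a.e.\ in $U$.
With $\Xi_i\coloneqq\sum_j\Xi_{ij}\,\de x_j$, this says that $\sum_i\Xi_i\wedge\de v_i=0$.
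Exterior differentiation and the product rule give
\begin{equation}\label{ae}
\sum_i\de\Xi_i\wedge\de v_i=0,\qquad v-u=\Xi\nabla\rho+\rho\dive\Xi\qquad\text{a.e.\ in }U.
\end{equation}
On $\{s_1(\nabla v)>\delta\}$ we have $\Xi\in SO(N)$, so the matrices $\Xi^\top\partial_k\Xi$ are skew a.e.\ on this set.

Fix a point of this set at which all these relations hold, $v$ is differentiable, $\Xi$ is $L^2$-differentiable, and $\rho$ and $\nabla\rho$ are $L^1$-differentiable, the differential of $\nabla\rho$ having trace $\Delta^a\rho$.
Almost every point of the set qualifies.
After rigid motions of the source and of the target, the point is the origin and
\[
v(0)=0,\qquad\nabla v(0)=S=\diag(s_1,\dots,s_N),\qquad\Xi(0)=\Id .
\]
Let $R(x)\coloneqq\exp\big(\sum_kx_k\partial_k\Xi(0)\big)\in SO(N)$.
Writing $\|\cdot\|_r$ for the $L^2$ mean over $B_r$, we have
\begin{equation}\label{close}
\|\Xi-\Id\|_r=O(r),\qquad\|\Xi-R\|_r=o(r).
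\end{equation}

{\bf Step 2: We show that $\dive\dive R(0)\leq0$.}
Put $\omega_{ijk}\coloneqq\partial_k\Xi_{ij}(0)=-\omega_{jik}$.
Expanding the exponential gives
\[
\sum_{i,j}\partial_i\partial_jR_{ij}(0)=-\frac12\sum_l\Big(\sum_j\omega_{ljj}\Big)^2-\frac12\sum_{l,i,j}\omega_{lij}\,\omega_{lji}.
\]
In the last sum, the terms with a repeated index are squares or vanish.
Consider three distinct indices, say $1,2,3$, and put $a=\omega_{231}$, $b=\omega_{312}$, $c=\omega_{123}$.
Their six permutations contribute $-2q$ to that sum, where $q\coloneqq ab+bc+ca$.
The coefficient of $\de x_1\wedge\de x_2\wedge\de x_3$ in \eqref{ae} gives
\[
s_1(b+c)+s_2(c+a)+s_3(a+b)=0 .
\]
We have $(a+b)(a+c)=a^2+q$, and likewise for the other two products.
If $q>0$, the three brackets would therefore be nonzero and of one sign.
This is impossible, since all $s_i$ are positive.
Hence $q\leq0$, and the claim follows.

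{\bf Step 3: A cut-off adapted to $v$.}
Let $w(x)\coloneqq v(x)-\delta x$ and $T\coloneqq S-\delta\,\Id$, which is positive definite.
The Lipschitz function $\phi(x)\coloneqq\int_0^1w(tx)\cdot x\,\de t$ satisfies $\phi(x)=\frac12x\cdot Tx+o(|x|^2)$ and
\[
\nabla\phi(x)-w(x)=\int_0^1t\,(\nabla v^\top-\nabla v)(tx)\,x\,\de t\qquad\text{for a.e.\ }x .
\]
As $\Xi^\top\nabla v$ is symmetric and $\nabla v$ is bounded, $|\nabla v^\top-\nabla v|\leq C|\Xi-\Id|$.
Minkowski's inequality, \eqref{close}, and the bound $|R-\Id||w|\leq C|x|^2$ yield
\begin{equation}\label{potential}
\|\nabla\phi-R^\top w\|_r=O(r^2).
\end{equation}
Let $c_0\coloneqq(s_1-\delta)/4$.
For small $r$, the function $\chi_r\coloneqq(c_0-\phi/r^2)^+$ on $B_r$ has compact support in $B_r$.
The test function $\zeta_r\coloneqq\chi_rw$ satisfies
\[
\nabla\zeta_r=\chi_r(\nabla v-\delta\,\Id)-r^{-2}\mathbf 1_{\{\chi_r>0\}}\,w\otimes\nabla\phi .
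\]
Since $\Xi$ is the projection of $\nabla v/\delta$ onto $\cB$, and $R\in SO(N)\subset\cB$, we have
\[
(\Xi-R):(\nabla v-\delta\,\Xi)\geq0,\qquad-(\Xi-R):(w\otimes R^\top w)=|w|^2-w\cdot\Xi R^\top w\geq0 .
\]
Consequently $(\Xi-R):\nabla\zeta_r\geq-e_r$ in $B_r$, where
\[
e_r\coloneqq C|\Xi-R|\big(|\Xi-\Id|+r^{-1}|\nabla\phi-R^\top w|\big).
\]
The functions $e_r$ are uniformly bounded, and $\fint_{B_r}e_r\,\de x=o(r^2)$ by \eqref{close} and \eqref{potential}.

By the $L^1$-differentiability of $\nabla\rho$ and Poincar\'e's inequality, there are a quadratic polynomial $P$ with $P(0)=0$ and constants $c_r\to\rho(0)$ such that $\fint_{B_r}|\rho-P-c_r|\,\de x=o(r^2)$.
Hence $\fint_{B_r}(\rho-\rho(0)-1)^+\,\de x=o(r^2)$, and so $\fint_{B_r}\rho\,e_r\,\de x=o(r^2)$.
We conclude that
\begin{equation}\label{tested}
\liminf_{r\to0}r^{-2}\fint_{B_r}\rho\,(\Xi-R):\nabla\zeta_r\,\de x\geq0 .
\end{equation}

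{\bf Step 4: Conclusion.}
The field
\[
z\coloneqq\dive\big(\rho(\Xi-R)\big)=v-u-R\nabla\rho-\rho\dive R
\]
is $L^1$-differentiable at the origin, and $z(0)=0$ by \eqref{ae}.
Let $Z$ be its differential.
Uniformly for $y\in B_1$,
\[
\zeta_r(ry)/r\to-\nabla\vartheta(y),\qquad\vartheta(y)\coloneqq\tfrac12\big((c_0-\tfrac12y\cdot Ty)^+\big)^2,
\]
and $\vartheta$ has compact support in $B_1$.
Integrating by parts in \eqref{tested}, we obtain
\[
0\leq\int_{B_1}Zy\cdot\nabla\vartheta\,\de y=-\tr Z\int_{B_1}\vartheta\,\de y .
\]
Thus $\tr Z\leq0$.
In $\tr Z$ the terms containing $\nabla\rho(0)$ cancel, because the matrices $\partial_kR(0)$ are skew. Therefore
\[
\tr Z=\tr S-\tr\nabla u(0)-\Delta^a\rho(0)-\rho(0)\dive\dive R(0).
\]
By Step 2, $\ell(\nabla v(0))=\tr S\leq\tr\nabla u(0)+\Delta^a\rho(0)\leq\ell(\nabla u(0))+\Delta^a\rho(0)$.
\end{proof}

\subsection{Truncation of the Jacobian}

Let $\T\coloneqq\R^N/\mathbb Z^N$.

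\begin{theorem}[truncation]\label{thm:trunc}
Let $u\in Ax+C^\infty(\T;\R^N)$ and $\eps>0$ be such that $\int_\T\ell(\nabla u)\,\de x+\eps<N$.
Then there exist an open set $U\subset\T$ and a map $v\in Ax+W^{1,\infty}(\T;\R^N)$ such that
\begin{enumerate}
\item[(i)] $\nabla v=\nabla u$ and $\ell(\nabla u)\leq N$ a.e.\ in $\T\setminus U$;
\item[(ii)] $\det\nabla v\leq1$ a.e.\ in $U$;
\item[(iii)] $N|U|\leq\int_U\ell(\nabla u)\,\de x+\eps$.
\end{enumerate}
\end{theorem}

In view of Lemma~\ref{lem:pointwise}, one would like to take for $\rho$ the solution of the obstacle problem $\Delta\rho=(N-\ell(\nabla u))\mathbf 1_{\{\rho>0\}}$.
This gives only a $W^{1,2}$ bound on $v$, which does not determine the integral of its Jacobian when $N\geq3$.
We therefore add to the equation for $\rho$ a source $\mu$ that acts where $\nabla v$ is large.
One estimate then shows both that $v$ is Lipschitz and that $\mu$ has small mass.

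\begin{proof}
Put $a\coloneqq\ell(\nabla u)\geq0$, and fix
\[
C_0\coloneqq\frac12\int_\T\big(|\nabla u|+N^{3/2}\big)^2\de x,\qquad k>C_0/\eps,\qquad\delta\coloneqq(k+1+N)^{1-N}.
\]
The function $\Phi(F)\coloneqq\max_{X\in\cB}\big(X:F-\frac\delta2|X|^2\big)$ is convex, and
\[
\nabla\Phi(F)=\Pi(F/\delta),\qquad0\leq\Phi(F)\leq|F|_1\leq\Phi(F)+N .
\]

{\bf Step 1: A regularized system.}
For $m\in\mathbb N$ let
\[
\mathcal C_m\coloneqq\Big\{\mu\in L^2(\T):0\leq\mu\leq m,\ \int_\T\mu\,\de x\leq\eps\Big\}.
\]
Given $\mu\in\mathcal C_m$, we solve in turn
\begin{align}
\Delta\rho&=N\tanh(m\rho)-a-\mu,\label{eq-rho}\\
v-u&=\tfrac1m\Delta v+\dive(\rho\,\Xi),\qquad\Xi\coloneqq\Pi(\nabla v/\delta).\label{eq-v}
\end{align}
The unique periodic solution of \eqref{eq-rho} is the minimizer of
\[
\int_\T\Big(\frac12|\nabla\rho|^2+\frac Nm\log\cosh(m\rho)-(a+\mu)\rho\Big)\de x .
\]
This functional is strictly convex.
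It is coercive on $W^{1,2}(\T)$, uniformly in $\mu\in\mathcal C_m$, because $0\leq\int(a+\mu)\leq\int a+\eps<N$.
Testing \eqref{eq-rho} with $\min\{\rho,0\}$ gives $\rho\geq0$.
By elliptic estimates and uniqueness, $\mu\mapsto\rho$ is continuous from $\mathcal C_m$ into $C^1(\T)$ and has relatively compact range.

The unique solution $v\in u+W^{1,2}(\T;\R^N)$ of \eqref{eq-v} is the minimizer of
\[
\int_\T\Big(\frac12|v-u|^2+\frac1{2m}|\nabla v|^2+\rho\,\Phi(\nabla v)\Big)\de x .
\]
By difference quotients, $\nabla v\in W^{1,2}$.
By the monotonicity of $\Pi$, the map $\rho\mapsto\nabla v$ is Lipschitz from $C^0$ into $L^2$.
Now put
\[
\tilde\mu\coloneqq m\min\{(\Phi(\nabla v)-k)^+,1\},\qquad\theta\coloneqq\frac{\eps}{\max\{\eps,\int_\T\tilde\mu\,\de x\}}.
\]
The map $\mu\mapsto\theta\tilde\mu$ sends $\mathcal C_m$ continuously into a compact subset of itself.
By Schauder's theorem it has a fixed point $\mu_m$.
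We denote the corresponding fields by $\rho_m$, $v_m$, $\Xi_m$.

{\bf Step 2: The uniform estimate.}
We omit the index $m$.
Since $\Pi$ is the projection onto a convex set, $\partial_j\Xi:\partial_j\nabla v\geq\delta|\partial_j\Xi|^2$.
Also $\Xi:\partial_j\nabla v=\partial_j(\Phi(\nabla v))$.
Hence
\[
\int_\T\dive(\rho\,\Xi)\cdot\Delta v=\sum_j\int_\T\partial_j(\rho\,\Xi):\partial_j\nabla v\geq\delta\int_\T\rho|\nabla\Xi|^2-\int_\T\Phi(\nabla v)\Delta\rho .
\]
Multiply \eqref{eq-v} by $-\Delta v$ and use $\Delta\rho\leq N-\mu$. This gives
\[
\int_\T\big(|\nabla v|^2+\delta\rho|\nabla\Xi|^2+\mu\,\Phi(\nabla v)\big)\leq\int_\T\big(\nabla u:\nabla v+N\Phi(\nabla v)\big).
\]
As $\Phi(F)\leq\sqrt N|F|$, we arrive at
\begin{equation}\label{apriori}
\int_\T\Big(\frac12|\nabla v_m|^2+\delta\rho_m|\nabla\Xi_m|^2+\mu_m\Phi(\nabla v_m)\Big)\de x\leq C_0 .
\end{equation}
The function $\mu_m$ vanishes where $\Phi(\nabla v_m)\leq k$.
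So $\int\mu_m\leq C_0/k<\eps$, which forces $\theta=1$.
Then $\mu_m=m$ where $\Phi(\nabla v_m)\geq k+1$, and \eqref{apriori} gives
\begin{equation}\label{tail}
\int_\T(\Phi(\nabla v_m)-k-1)^+\,\de x\leq C_0/m .
\end{equation}

{\bf Step 3: The limit $m\to\infty$.}
We pass to subsequences without relabeling.
The functions $v_m-u$ have mean zero, so they converge weakly in $W^{1,2}$ to some $v-u$.
By \eqref{tail} and convexity,
\begin{equation}\label{lip}
|\nabla v|_1\leq k+1+N\quad\text{a.e.}
\end{equation}
Since $\|\Delta\rho_m\|_{L^1}\leq2N$, the functions $\rho_m-\int\rho_m$ are bounded in $W^{1,q}$ for $q<N/(N-1)$.
The means are bounded too.
Otherwise $\tanh(m\rho_m)\to1$ in measure along a subsequence, which contradicts $N\int\tanh(m\rho_m)\leq\int a+\eps<N$.
Thus $\rho_m\to\rho$ in $L^q$ and a.e., $\tanh(m\rho_m)\wsto\chi$ in $L^\infty$, and $\mu_m\wsto\mu$ as measures. The limits satisfy
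\begin{equation}\label{limit-rho}
\Delta\rho=N\chi-a-\mu,\qquad0\leq\chi\leq1,\qquad\mu\geq0,\qquad\mu(\T)\leq\eps .
\end{equation}

Let $U$ be the union of all open balls $B$ such that $\liminf_m\inf_B\rho_m>0$.
Clearly $\chi=1$ a.e.\ in $U$.
Since $\rho_m\geq0$ and $\Delta\rho_m\leq N$, the mean value inequality gives
\[
\inf_{B_r(x_0)}\rho_m\geq2^{-N}\fint_{B_r(x_0)}\rho_m\,\de x-2r^2 .
\]
Therefore $U$ contains every Lebesgue point at which $\rho$ is positive, and $\rho=0$ a.e.\ outside $U$.

By \eqref{apriori}, the fields $\Xi_m$ converge weakly in $W^{1,2}_{\rm loc}(U)$, and strongly in $L^2_{\rm loc}(U)$, to some $\Xi$ with values in $\cB$.
The inequalities $(\Xi_m-X):(\nabla v_m-\delta\,\Xi_m)\geq0$ for $X\in\cB$ pass to the limit.
Hence $\Xi=\Pi(\nabla v/\delta)$ in $U$.
Moreover,
\[
|\nabla(\rho_m\Xi_m)|\leq\sqrt N|\nabla\rho_m|+\sqrt{\rho_m}\,\big(\sqrt{\rho_m}\,|\nabla\Xi_m|\big)
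\]
is bounded in $L^p$ for some $p>1$.
So $\rho_m\Xi_m$ converges weakly in $W^{1,p}$ to a field $\Sigma$, which equals $\rho\,\Xi$ in $U$ and vanishes a.e.\ outside $U$.
Equation \eqref{eq-v} becomes $v=u+\dive\Sigma$.

{\bf Step 4: Proof of (i)--(iii).}
The gradient of a Sobolev function vanishes a.e.\ on its zero set.
So, a.e.\ outside $U$, we have $v=u$, $\nabla v=\nabla u$, and $\nabla\rho=0$.
At density points of $\{\nabla\rho=0\}$ the $L^1$-differential of $\nabla\rho$ vanishes.
Hence $\Delta^a\rho=0$ a.e.\ outside $U$, and \eqref{limit-rho} gives $a\leq N\chi\leq N$ there.
This proves (i).
Integrating \eqref{limit-rho} over $\T$, we get
\[
N|U|=\int_Ua\,\de x+\int_{\T\setminus U}(a-N\chi)\,\de x+\mu(\T)\leq\int_Ua\,\de x+\eps,
\]
which is (iii).

Finally, Lemma~\ref{lem:pointwise} applies in $U$, and $\Delta^a\rho\leq N-a$.
So $\ell(\nabla v)\leq N$ at almost every point of $U$ where $s_1(\nabla v)>\delta$, and there $\det\nabla v\leq1$ by \eqref{amgm}.
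Where $s_1(\nabla v)\leq\delta$, \eqref{lip} gives $\det\nabla v\leq\delta(k+1+N)^{N-1}=1$.
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
By Lemma~\ref{lem:Lambda}, only quasiconvexity remains to be shown.
Let $u\in Ax+C^\infty(\T;\R^N)$.
By Jensen's inequality,
\[
\int_\T\Lambda(\nabla u)\,\de x\geq\int_\T\ell(\nabla u)\,\de x-N+1\geq\ell(A)-N+1 .
\]
It therefore suffices to prove that $\int_\T\Lambda(\nabla u)\geq\det A$ when $\ell(A)\leq N$.
If $\int_\T\ell(\nabla u)\geq N$, this follows from the first inequality above and \eqref{amgm}.
Otherwise Theorem~\ref{thm:trunc} applies for all small $\eps$, and
\begin{align*}
\int_\T\Lambda(\nabla u)\,\de x&\geq\int_{\T\setminus U}\det\nabla u\,\de x+\int_U(\ell(\nabla u)-N+1)\,\de x\\
&\geq\int_{\T\setminus U}\det\nabla v\,\de x+|U|-\eps\geq\int_\T\det\nabla v\,\de x-\eps=\det A-\eps .\qedhere
\end{align*}
\end{proof}

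\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $A=R_1\diag(s_1,\dots,s_N)R_2$ as in Section~\ref{sec:setting}.

\subsection{Upper bound}
By Lemma~\ref{lem:cell}(iii), $h$ is rank-one convex and $\kappa$-Lipschitz, and it vanishes on $SO(N)$.
So $h\leq2\kappa$ on $O(N)\setminus SO(N)$.
The function $\xi\mapsto h(R_1\diag(\xi)R_2)$ is separately convex.
At the vertices of $[-1,1]^N$ it is bounded by the separately affine function $\kappa(1-\xi_1\cdots\xi_N)$, and hence the same bound holds on the whole cube.
Therefore
\[
h(A)\leq h(\Pi(A))+\kappa|A-\Pi(A)|_1\leq\kappa K(A).
\]

\subsection{Lower bound}
By Lemma~\ref{lem:cell}(iii), it is enough to find a quasiconvex $1$-Lipschitz function $V\leq D$ with $V(A)=K(A)$.
Since $D$ and $K$ are invariant under rotations on both sides, we may assume $R_1=R_2=\Id$.
If $s_1\geq1$, we take $V=\ell-N$.

Suppose that $s_1<1$, and let $k\geq1$ be the largest index with $s_k\leq1$.
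For $F\in\M$, denote by $F'$ its upper left $k\times k$ block and by $F''$ the complementary diagonal block.
An empty block has trace $0$ and determinant $1$.
With $\Lambda_1(x)\coloneqq x$, put
\begin{equation}\label{Vk}
V(F)\coloneqq1+\Lambda_k\big((JF)'\big)+\tr F''-(N-k).
\end{equation}
This function is quasiconvex, by Theorem~\ref{thm:qc} in dimension $k$ and Fubini's theorem.
It is $1$-Lipschitz, because $|F'|_1+|F''|_1\leq|F|_1$.

If $R\in SO(N)$, then $R'$ and $R''$ are contractions, and $\det R'=\det R''$ by Jacobi's identity for complementary minors.
Lemma~\ref{lem:Lambda}(i), which is trivial in dimension one, gives
\[
V(R)\leq1-\det R'+(N-k-1+\det R'')-(N-k)=0 .
\]
Hence $V\leq D$.
Finally,
\[
V(A)=1-s_1\cdots s_k+\sum_{i>k}(s_i-1)=K(A).
\]
The last equality also holds when $s_1<-1$, in which case $k=1$.
This proves the bounds on $h$.
Taking $W=D$ and $\kappa=1$ in Lemma~\ref{lem:cell}(iii) shows that $K$ is the quasiconvex envelope of $D$.

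\subsection{Minimization in $G$}
Assume that $\eta=0$ and that \eqref{lin} holds.
We have $H(A,B)\geq\kappa K(A)$ and $H(A,0)\leq W(0)+\kappa|A|_1$.
Hence $H^\infty(A,B)\geq\kappa|A|_1$, with equality for $B=0$.
By Alberti's rank-one theorem \cite{Alb}, the nuclear and Euclidean norms of $\de D^sg/\de|D^sg|$ agree $|D^sg|$-a.e.
So \eqref{rep} shows that $I(g,G;\Omega)$ is at least the right-hand side of \eqref{minG}.

For every competitor in the definition of $H(A,B)$,
\begin{equation}\label{jumpmean}
\int_{S_u}|[u]|\,\de\cH^{N-1}\geq\Big|\int_{S_u}[u]\otimes\nu_u\,\de\cH^{N-1}\Big|_1=|A-B|_1 .
\end{equation}
Thus $H(A,\cdot)$ attains its minimum, and its minimizers satisfy $|B|\leq C(1+|A|)$.
A measurable selection $G(x)$ of minimizers of $H(\nabla g(x),\cdot)$ is integrable and gives equality in \eqref{minG}. \qed

\section{The full density in the plane}\label{sec:plane}

In this section $N=2$, and we normalize $\kappa=1$.
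We write $F=(z,w)\in\mathbb C^2$ if $Fx=zx+w\bar x$. Then
\[
\det F=|z|^2-|w|^2,\qquad|F|_\infty=|z|+|w|,\qquad|F|_1=2\max\{|z|,|w|\},
\]
and $SO(2)=\{(z,0):|z|=1\}$.
The nuclear distance from $F$ to the convex hull of $SO(2)$ is
\[
d(F)\coloneqq2\max\{|z|-1,|w|\}.
\]
One has $K=1-\det$ on $\cB$ and $K=d$ outside $\cB$.

\begin{theorem}\label{thm:plane}
Let $N=2$, $\kappa=1$, and $W=\gamma D$ with $\gamma\geq1$. Then, for all $A,B\in\M$,
\begin{equation}\label{Hplane}
H(A,B)=(\gamma-1)\,d(B)+\max\big\{K(A),\ d(B)+|A-B|_1\big\}.
\end{equation}
Consequently, for every measure structured deformation,
\[
I(g,G;\Omega)=\int_\Omega H(\nabla g,G^a)\,\de x+\gamma|G^s|_1(\Omega)+|D^sg-G^s|_1(\Omega),
\]
where the total variations are taken with respect to the nuclear norm.
\end{theorem}

\begin{proof}
The formula for $I$ follows from \eqref{Hplane} and \eqref{rep}.

{\bf Lower bound.}
Let $u$ be a competitor for $H(A,B)$.
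By Jensen's inequality, $\int_QD(\nabla u)\,\de x\geq d(B)$.
By \eqref{jumpmean}, the total jump of $u$ is at least $|A-B|_1$.
By Theorem~\ref{thm:main}, the sum of these two integrals is at least $K(A)$.
Together these give ``$\geq$'' in \eqref{Hplane}.

{\bf Upper bound.}
Choose $|b_0|\leq1$ with $|B-(b_0,0)|_1=d(B)$.
By the singular value decomposition,
\[
B-(b_0,0)=\sum_{j\leq p}t^0_jM_j,\qquad A-B=\sum_{p<j\leq n}t^0_jM_j .
\]
Here $t_j^0\geq0$, the matrices $M_j=(\alpha_j,\beta_j)$ have $|\alpha_j|=|\beta_j|=1$, and the nuclear norm of each sum is twice the sum of its coefficients.
Adding two opposite terms to the second sum if necessary, we arrange that $2\sum_{j}t_j^0$ equals the maximum in \eqref{Hplane}.
For $(b,t)\in\mathbb C\times[0,+\infty)^n$ put
\begin{gather*}
z\coloneqq b+\sum_jt_j\alpha_j,\qquad w\coloneqq\sum_jt_j\beta_j,\qquad P\coloneqq\sum_jt_j,\qquad q\coloneqq2P-1+|z|^2-|w|^2,\\
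\Gamma(b,t)\coloneqq\hat H\Big((z,w),\ (b,0)+\sum_{j\leq p}t_jM_j\Big)-2\gamma\sum_{j\leq p}t_j-2\sum_{j>p}t_j .
\end{gather*}
Note that $|w|\leq P$.
By Lemma~\ref{lem:cell}(i) it suffices to prove $\Gamma(b_0,t^0)\leq0$.
By the same lemma, $\Gamma$ is convex along lines on which $|\dot z|=|\dot w|$.
The definition of $\hat H$ shows that $\Gamma$ is nonincreasing in each $t_j$, and that $\Gamma\leq0$ if $|b|=1$.

We first look at the segment $(b_0,\theta t^0)$, $0\leq\theta\leq1$.
At $\theta=0$ we have $q\leq0$.
If $P=1$ at some point of the segment, then $q\geq0$ there.
If instead $P<1$ at $\theta=1$, then $q\geq0$ at $\theta=1$.
Indeed, for $A\in\cB$ this is the inequality $2P\geq K(A)$.
For $A\notin\cB$ we have $|z|>1-|w|>0$, and so $q\geq2P-2|w|\geq0$.
In either case the segment contains a point with $q=0$ and $P\leq1$.
By monotonicity, it remains to show that
\begin{equation}\label{claim}
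\Gamma(b,t)\leq0\qquad\text{whenever }q=0\text{ and }P\leq1 .
\end{equation}

Call $j$ active if $t_j>0$.
We prove \eqref{claim} by induction on the number of active indices.
If there is none, then $|b|=1$.
If $j$ is the only one, then $z=(1-P)\omega$ with $|\omega|=1$, and
\[
(b,t)=(1-P)(\omega,0)+P(-\alpha_j,e_j).
\]
Both endpoints have $|b|=1$, and $|\dot z|=|\dot w|$ along the segment joining them.
So $\Gamma(b,t)\leq0$.

Suppose that two indices $i,j$ are active.
Choose $\dot t$ supported in $\{i,j\}$, with $\dot t_i>0>\dot t_j$, such that
\[
\dot t_i(1-w\cdot\beta_i)+\dot t_j(1-w\cdot\beta_j)=0,
\]
where the dot product is that of $\R^2$.
If $\beta_i=\beta_j$, we take $\dot t_j=-\dot t_i$.
If not, then $|w|<1$, so both brackets are positive and such a choice exists.
This determines $\dot w$, and $\dot P=w\cdot\dot w$.
Choose $\dot b$ so that $z\cdot\dot z=0$ and $|\dot z|=|\dot w|$.
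Then $q$ vanishes on the whole line.
Follow the line in both directions until $t_i$ or $t_j$ vanishes.

If $P=1$ at an interior point of this segment, then $q=0$ forces $|w|=1$ there.
In that case $\beta_i=\beta_j$ and $P$ is constant.
Hence $P\leq1$ on the segment in all cases.
Both endpoints have fewer active indices, and \eqref{claim} follows by convexity.
\end{proof}

\section{Elastic bodies under compression}\label{sec:elastic}

We return to arbitrary $N\geq2$ and consider
\[
W(F)=\dist^2(F,SO(N))=\sum_{i=1}^N(s_i-1)^2 .
\]
Let $e=e(\kappa)\in(0,1/N)$ be the solution of
\begin{equation}\label{def-e}
\frac\kappa2=-\frac{2(N-1)}{N^2}\log(1-Ne)-\frac{N-2}{N}\,e .
\end{equation}
The right-hand side increases from $0$ to $+\infty$, with derivative larger than $1$.
So $e$ is well defined, $e<\kappa/2$, and $e$ increases from $0$ to $1/N$ as $\kappa$ runs through $(0,+\infty)$.

\begin{theorem}\label{thm:elastic}
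Let $W=\dist^2(\cdot,SO(N))$ and $\kappa>0$.
\begin{enumerate}
\item[(i)] If $|A|_\infty\leq1-e$, then
\begin{equation}\label{h-elastic}
h(A)=Ne^2+2e(1-e)-\frac{2e}{(1-e)^{N-1}}\det A .
\end{equation}
\item[(ii)] For $t\geq0$, the map $x\mapsto tx$ minimizes $E(\cdot;Q)$ among all $SBV$ maps with the same trace if and only if $1-e\leq t\leq1+\kappa/2$.
\item[(iii)] If $|A|_\infty\leq\frac{N-1}N$, the quasiconvex envelope of $W$ is
\[
W^{\rm qc}(A)=\frac{3N-2}{N^2}-\frac2N\Big(\frac N{N-1}\Big)^{N-1}\det A .
\]
\end{enumerate}
\end{theorem}

A criterion based on the traction alone would give the symmetric range $|t-1|\leq\kappa/2$.
Since $e<\kappa/2$, it overestimates the strength in compression.

\begin{proof}
{\bf Step 1: A quasiconvex comparison function.}
Put $t_0\coloneqq1-e$ and $t_1\coloneqq1+\kappa/2$.
Let $y$ solve
\[
y'=N-\frac{2(N-1)}y,\qquad y(t_0)=2t_0 .
\]
By separation of variables, \eqref{def-e} is equivalent to $y(t_1)=2$.
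On $[t_0,t_1]$ we have $\frac{2(N-1)}N<y\leq2$ and $0<y'\leq1$, and hence $y\leq2t$.
Define
\[
\sigma(t)\coloneqq y-t,\qquad p(t)\coloneqq2(1-\sigma),\qquad c(t)\coloneqq\frac{p'(t)}{(N-1)t^{N-2}}=\frac{2(2-y)}{y\,t^{N-2}},
\]
and set $c(t)\coloneqq0$ for $t>t_1$.
Then $|\sigma|\leq t$, the function $c$ is nonincreasing, and
\begin{equation}\label{c-bound}
c(t_1)=0,\qquad c(t_0)t_0^{N-1}=p(t_0)=2e,\qquad p(t_1)=\kappa,\qquad c(t)\,t^{N-2}\leq\frac2{N-1}.
\end{equation}
With $b\coloneqq Ne^2+2et_0$, set
\[
V(F)\coloneqq b+\int_{t_0}^{t_1}(-c'(\tau))\,\tau^N\Lambda(JF/\tau)\,\de\tau .
\]
Integration by parts gives
\begin{equation}\label{parts}
\int_{t_0}^t(-c'(\tau))\,\tau^{N-1}\,\de\tau=p(t)-c(t)t^{N-1}\qquad\text{for }t\in[t_0,t_1].
\end{equation}
By Theorem~\ref{thm:qc}, $V$ is therefore quasiconvex and $\kappa$-Lipschitz.
For $|F|_\infty\leq t_0$ it equals $b-c(t_0)\det F$, which is the right-hand side of \eqref{h-elastic}.
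Like $W$ and $h$, it depends only on $s_1,\dots,s_N$.
In the next two steps we show that $V\leq W$, so that $V\leq h$.

{\bf Step 2: Reduction to $s_2=\dots=s_N$.}
Only $N\geq3$ needs an argument.
Suppose $s_i<s_j$ with $i,j\geq2$, and move these two values towards each other, keeping their sum fixed.
Then $\lambda\coloneqq\ell(JF)=s_2+\dots+s_N-s_1$ is unchanged.
If $s_is_j$ increases by $\xi$, then $W$ decreases by $2\xi$ and $\det F$ changes by $\pi\xi$, where $\pi\coloneqq\prod_{l\neq i,j}s_l$.
We claim that $V$ decreases by at most $2\xi$.

The quantity $\tau^N\Lambda(JF/\tau)$ is constant along the motion if $\lambda>N\tau$.
Otherwise it equals
\[
\max\{-\det F,\ \tau^{N-1}(\lambda-(N-1)\tau)\}.
\]
If $\pi\leq0$, it does not decrease.
If $\pi>0$, then $\det F>0$, and it is constant unless $\tau>\lambda/(N-1)$.
So $V$ decreases by at most $\pi c(\bar\tau)\xi$, where $\bar\tau\coloneqq\max\{t_0,\lambda/(N-1)\}$.
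The $N-2$ factors of $\pi$ are positive, with sum $\lambda+2s_1-s_i-s_j\leq\lambda$.
By \eqref{c-bound},
\[
\pi\,c(\bar\tau)\leq\Big(\frac{\lambda}{N-2}\Big)^{N-2}\frac{2}{(N-1)\bar\tau^{N-2}}\leq\frac2{N-1}\Big(\frac{N-1}{N-2}\Big)^{N-2}\leq2 .
\]
Thus $W-V$ does not increase.
Finitely many such motions lead to a matrix $F_{s,t}\coloneqq\diag(s,t,\dots,t)$ with $|s|\leq t$.

{\bf Step 3: The inequality $V\leq W$ at $F_{s,t}$.}
On $[-t_0,t_0]^N$ the function $\sum(s_i-1)^2+c(t_0)\prod s_i-b$ is convex, since its Hessian is diagonally dominant by \eqref{c-bound}.
It vanishes, together with its gradient, at $(t_0,\dots,t_0)$.
This settles the case $t\leq t_0$.

By Lemma~\ref{lem:Lambda},
\begin{equation}\label{axial}
\tau^N\Lambda(JF_{s,t}/\tau)=
\begin{cases}
-s\,t^{N-1}&\text{if }t\leq\tau,\\
\tau^{N-1}\big((N-1)(t-\tau)-s\big)&\text{if }t>\tau .
\end{cases}
\end{equation}
For $t\in[t_0,t_1]$, \eqref{parts} then gives $V(F_{s,t})=\alpha(t)-p(t)s$, where $\alpha(t_0)=b$ and $\alpha'=(N-1)p-tp'$.
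Hence $W(F_{s,t})-V(F_{s,t})=(s-\sigma(t))^2+\beta(t)$, with
\[
\beta\coloneqq p-\frac{p^2}4+(N-1)(t-1)^2-\alpha .
\]
We have $\beta(t_0)=0$ and $\beta'=p'y-2(N-1)(2-y)=0$. Thus
\begin{equation}\label{contact}
W(F_{s,t})-V(F_{s,t})=(s-\sigma(t))^2\qquad\text{for }t\in[t_0,t_1].
\end{equation}
For $t>t_1$ we have $V(F_{s,t})=\alpha(t_1)+(N-1)\kappa(t-t_1)-\kappa s$.
The difference is then $(s-\sigma(t_1))^2+(N-1)(t-t_1)^2\geq0$.

{\bf Step 4: The upper bound in (i).}
Let $t(r)$ solve $r\,t'(r)=-y(t(r))$ with $t(1)=t_0$, down to the radius $r_1\in(0,1)$ at which it reaches $t_1$.
Put $t(r)\coloneqq t_1$ for $r<r_1$, and let $v(x)\coloneqq t(|x|)x$ on $B_1$.

For $|x|>r_1$, the matrix $J\nabla v$ has the signed singular values $(\sigma(t),t,\dots,t)$.
At such matrices $h\leq W=V$, by \eqref{contact}.
For $|x|<r_1$ we have $J\nabla v=t_1J$.
Since $V(F_{s,t_1})$ is affine in $s$ with slope $-\kappa$,
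\[
h(t_1J)\leq W(F_{\sigma(t_1),t_1})+\kappa(t_1+\sigma(t_1))=V(t_1J).
\]
So $h(J\nabla v)\leq V(J\nabla v)$ a.e.\ in $B_1$.

Fix $\tau\in(t_0,t_1)$, and let $B'$ be the ball $\{t(|x|)>\tau\}$.
By \eqref{axial}, $\tau^N\Lambda(\nabla v/\tau)$ equals $\det\nabla v$ outside $B'$, and $\tau^{N-1}(\dive v-(N-1)\tau)$ inside.
As $v=\tau x$ on $\partial B'$, both expressions have integral $\tau^N|B'|$ over $B'$.
So the mean of $\tau^N\Lambda(\nabla v/\tau)$ over $B_1$ is $t_0^N$.
The quasiconvexity of $h$ now gives
\[
h(t_0J)\leq\fint_{B_1}V(J\nabla v)\,\de x=b+c(t_0)t_0^N=V(t_0J).
\]
Also $h(t_0\Id)\leq W(t_0\Id)=V(t_0\Id)$.
Thus $h\leq V$ at the diagonal matrices with entries $\pm t_0$.
Separate convexity, as in Section~\ref{sec:proof}, extends this to all $A$ with $|A|_\infty\leq t_0$.
This proves (i).

{\bf Step 5: Proof of (ii).}
We must decide when $h(t\,\Id)=W(t\,\Id)$.

For $0\leq t<t_0$, the difference $W-h$ equals $N(t-1)^2+c(t_0)t^N-b$.
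This function is strictly convex and has a double zero at $t_0$, so it is positive.

For $t_0\leq t<1$, choose $\kappa'\leq\kappa$ with $e(\kappa')=1-t$.
By (i) equality holds for $\kappa'$.
It then holds for $\kappa$, since $h$ is nondecreasing in $\kappa$.

For $1\leq t\leq t_1$, the affine function $W(t\,\Id)+2(t-1)(\tr F-Nt)$ is $\kappa$-Lipschitz.
It lies below $W$, because $W\geq(\ell-N)^2/N$ and $\tr\leq\ell$.
So equality holds.

For $t>t_1$, we have $h(t\,\Id)\leq W(t_1\Id)+N\kappa(t-t_1)<W(t\,\Id)$.

{\bf Step 6: Proof of (iii).}
Since $W^{\rm qc}\geq h$ for every $\kappa$, letting $\kappa\to\infty$ in (i) gives ``$\geq$''.
Now let $t_0=\frac{N-1}N$ and $v(x)\coloneqq t(|x|)x$, with $t(r)\coloneqq t_0(1-2\log r)$.
Then $v\in t_0x+W_0^{1,2}(B_1;\R^N)$, and $J\nabla v$ has the signed singular values $(2t_0-t,t,\dots,t)$.
Over $B_1$, the function $t(|x|)$ has mean $t_0(1+2/N)$ and variance $4t_0^2/N^2$.
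As $W$ has quadratic growth,
\[
W^{\rm qc}(t_0J)\leq\fint_{B_1}\big((2t_0-t-1)^2+(N-1)(t-1)^2\big)\,\de x=\frac1N+\frac{4(N-1)}{N^2}.
\]
Also $W^{\rm qc}(t_0\Id)\leq1/N$.
These are the values claimed in (iii), and separate convexity concludes the proof.
\end{proof}

\section{Further properties and examples}\label{sec:further}

For Lipschitz maps, the integral of the Jacobian depends only on the boundary values.
Theorem~\ref{thm:qc} gives the exact extent to which this can fail in the presence of cracks.

\begin{proposition}\label{prop:jacobian}
Let $g\colon\R^N\to\R^N$ be $1$-Lipschitz.
Let $u\in SBV(\Omega;\R^N)$ satisfy $|\nabla u|_\infty\leq1$ a.e.\ and $u=g$ on $\partial\Omega$. Then
\[
\Big|\int_\Omega\det\nabla u\,\de x-\int_\Omega\det\nabla g\,\de x\Big|\leq\int_{\Omega\cap S_u}|[u]|\,\de\cH^{N-1},
\]
and the constant $1$ on the right-hand side is optimal.
\end{proposition}

\begin{proof}
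By Kirszbraun's theorem we may modify $g$ outside $\overline\Omega$ so that it has compact support.
Extend $u$ by $g$.
Apply Lemma~\ref{lem:cell}(ii) on a large cube, with $V=\Lambda$, $\kappa=1$, and $A=0$, to $u$ and to $Ju$.
Since $\Lambda=\det$ on $\cB$ and $\int_{\R^N}\det\nabla g\,\de x=0$, the inequality follows.

For optimality, take $g(x)=(0,x_2,\dots,x_N)$.
Let $u_n=g+\frac1n\{nx_1\}e_1$ in a cube $Q'\Subset\Omega$, and $u_n=g$ elsewhere.
Then both sides tend to $|Q'|$.
\end{proof}

\begin{remark}
Choksi and Fonseca asked whether $H(A,B)$ is the sum of a function of $B$ and a function of $A-B$.
Larsen \cite{Lar} showed that this can fail for a suitably chosen surface density.
Theorem~\ref{thm:plane} exhibits the coupling explicitly for $\psi=|\lambda|$.
Indeed, $H(0,0)-H(\Id,\Id)=1$, whereas $H(\Id,0)-H(2\,\Id,\Id)=0$.
\end{remark}

\begin{remark}
Formula \eqref{Hplane} is special to the plane.
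Let $N=3$, $\kappa=1$, $W=D$, $A=0$, and $B=e_3\otimes e_3$.
Then $B$ lies in the convex hull of $SO(3)$, so the analogue of \eqref{Hplane} would give the value $1$.
Let $u$ be a competitor, and let primes on vectors denote their first two components.
Use $D\geq V$, with $V$ as in \eqref{Vk} for $k=2$, and argue as in Lemma~\ref{lem:cell}(ii). This gives
\[
\int_QD(\nabla u)\,\de x\geq1-\int_{S_u}|[u]'|\,|\nu_u'|\,\de\cH^{2}.
\]
Moreover, $\int_{S_u}|[u]_3|\,|(\nu_u)_3|\,\de\cH^2\geq1$.
By the Cauchy--Schwarz inequality, $H(0,B)\geq2$.

We do not determine the full dependence of $H$ on $B$ for $N\geq3$, nor the envelope $W^{\rm qc}$ outside the ball in Theorem~\ref{thm:elastic}(iii).
\end{remark}

\end{document}
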